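\documentclass[11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{innercustomcor}{Corollary}
\newenvironment{customcor}[1]
{\renewcommand\theinnercustomcor{#1}\innercustomcor}{\endinnercustomcor}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\Halg}{H_2^{\mathrm{alg}}}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\vol}{vol}
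\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Integral curve classes in the movable cone: smooth curves and linear sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension at least three, and fix a closed cone in the interior of its movable cone of curves. We prove that all but finitely many algebraic classes of $H_2(X,\ZZ)$ in this cone are classes of smooth irreducible curves with ample normal bundle. No multiple, sum or limit is taken. The curves are linear sections of a projective variety that is isomorphic in codimension one to the blowup of $X$ along a curve. To build this variety, we contract the exceptional divisors of a Fujita approximation after blowing up generic curves with prescribed jets. The theorem also answers the smooth case of a question of Boucksom--Demailly--P\u{a}un--Peternell.
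\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a smooth projective surface, a divisor class far enough inside the ample cone is very ample, so it is the class of a smooth irreducible curve. In higher dimension the corresponding cone is the \emph{movable cone} $\Mov(X)$, the closed convex cone generated by curves whose deformations cover $X$. It is dual to the cone of pseudoeffective divisors \cite{BDPP}. This determines the cone, but it says little about an individual class in it. The curves found in the proof of duality are images of complete intersections on blowups of $X$. They may be very singular, and a given class is reached only as a limit of combinations of them.

Throughout, $X$ is a smooth complex projective variety of dimension $n\geq 3$, and $\Halg(X)\subset H_2(X,\ZZ)$ is the subgroup generated by algebraic curves. We ask:
\begin{center}
(Q) Which movable classes in $\Halg(X)$ are classes of smooth irreducible curves?
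\end{center}

\subsection{Smooth curves in integral classes}

Call a smooth irreducible curve in $X$ \emph{basepoint free} if it lies in an irreducible family of such curves whose total space is flat over $X$. A general member of the family then misses any given subset of codimension two. Our main result answers (Q) for large classes away from the boundary of the cone.

\begin{customthm}{A}\label{thmA}
Let $K\subset N_1(X)$ be a closed cone such that $K\setminus\{0\}$ lies in the interior of $\Mov(X)$. With finitely many exceptions, every $\beta\in\Halg(X)$ with numerical class in $K$ is the class of a smooth irreducible curve that is basepoint free and has ample normal bundle.
\end{customthm}

The exceptions are needed, and $K$ cannot be replaced by the whole interior; see Section \ref{sec:examples}. If $X$ satisfies the integral Hodge conjecture for one-cycles, the theorem applies to all integral Hodge classes in $K$.

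\subsection{Curve classes as linear sections}

Theorem \ref{thmA} comes from the following analogue of very ampleness.

\begin{customthm}{B}\label{thmB}
Let $K$ be as above. For all but finitely many $\beta\in\Halg(X)$ with numerical class in $K$, there exist
\begin{enumerate}[(i)]
\item a closed subset $W\subset X$ of codimension at least two,
\item a smooth, possibly disconnected, closed curve $R\subset X\setminus W$, and
\item a projective variety $X'\subset\PP^N$ containing $\Bl_R(X\setminus W)$ as an open subset whose complement has codimension at least two,
\end{enumerate}
such that a general linear curve section of $X'$ maps isomorphically onto a curve of class $\beta$ in $X$.
\end{customthm}

Passing from classes to rays gives the following.

\begin{customcor}{C}\label{corC}
Every rational ray in the interior of $\Mov(X)$ is spanned by a smooth irreducible basepoint free curve with ample normal bundle. In particular, such curves generate $\Mov(X)$ as a closed cone.
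\end{customcor}

\subsection{Contracting exceptional divisors}

An interior class of $\Mov(X)$ is close to $\mu_*A^{n-1}$, where $\mu\colon Y\to X$ is birational and $A$ is ample. Complete intersections on $Y$ meet the exceptional divisor $E$, and this is what makes their images singular. We would like to contract $E$, but no minimal model program is available for an arbitrary divisor. Instead, we blow up three systems of curves.

The first system passes through the points where a complete intersection meets $E$. Blowing it up changes $A$ into a nef divisor $L$ with $L^{n-1}\cdot E=0$. The second system follows a new complete intersection to a bounded order along $E$. Blowing it up removes the obstruction to semiampleness, and $E$ can then be contracted. The third system is disjoint from $E$, and corrects the homology class exactly.

Two estimates make this work. The degree of the first system is controlled by $A^{n-1}\cdot K_{Y/X}$, which can be made small (Proposition \ref{prop:fujita}). Also, blowing up many independent generic curves of small total degree uses up little positivity (Lemma \ref{lem:curves}).

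\subsection{Motivation and prior work}

Boucksom--Demailly--P\u{a}un--Peternell showed that curves with nef normal sheaf generate $\Mov(X)$, and asked whether nef can be replaced by ample \cite[Section 2]{BDPP}. The closest earlier work is by Wu \cite{Wu}, who proves this for singular curves with ample normal sheaf. For smooth curves he treats Mori dream spaces, klt pairs with nef anticanonical class, and certain products and blowups, and he leaves the general case as \cite[Question 1.3]{Wu}. Corollary \ref{corC} answers that question. It also identifies $\Mov(X)$ with the basepoint free cone of curves of Fulger--Lehmann, who treated Mori dream spaces by using their small modifications \cite[Example 5.11]{FL}. Theorem \ref{thmB} supplies a substitute for these modifications on every $X$.

Concerning individual curves, Lehmann--Xiao showed that the rays of irreducible, possibly singular, movable curves are dense in $\Mov(X)$ \cite{LX}. Ottem showed that a strictly nef smooth curve with ample normal bundle has class in the interior of $\Mov(X)$ \cite{Ott}. Theorem \ref{thmA} is an integral converse to his result.

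Several of our tools have earlier forms. Proposition \ref{prop:fujita} is a version of Li's conjecture on special Fujita approximations \cite{Li}, which to our knowledge was proved by Trusiani \cite{Tru}. We claim no novelty for it, but include a short proof, using the multiplier ideal argument of \cite{DEL} and differentiation of sections in the spirit of \cite{EKL}. Lemma \ref{lem:points} is a variant of K\"uchle's estimate for Seshadri constants at many general points \cite{Kuc}. The lifting of arcs in Proposition \ref{prop:jets} is the usual one from motivic integration \cite{DL}. The use of residual intersections to produce smooth cycles goes back to Hironaka \cite{Hir}.

\subsection{Further work}

Our proof does not bound the exceptional classes. It would be interesting to know whether Theorem \ref{thmA} holds on a translate of the whole movable cone, as it does for surfaces. We also prescribe only the homology class of the curve, and not its class modulo algebraic equivalence.

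\subsection{Notation and conventions}

The spaces $N^1$ and $N_1$ have real coefficients. By the Lefschetz theorems, $\Halg(X)\to N_1(X)$ has finite kernel and its image is a lattice. For curve classes, $\alpha\leq\alpha'$ means $\alpha'-\alpha\in\Mov(X)$. We usually omit pullbacks of divisors from the notation. We fix a very ample divisor $H$ on $X$ such that $T_X(H)$ is globally generated, $H^1(X,\cO(H))=0$, and $K_X+(n+1)H$ is effective.

For a birational morphism $\mu\colon Y\to X$ with $Y$ smooth and projective, $\Exc(\mu)$ is the reduced exceptional divisor. It is the support of $K_{Y/X}$, and it is the full preimage of a closed subset of codimension at least two.

The letter $k$ denotes a countable algebraically closed subfield of $\CC$ over which the ambient variety is defined. We fix one such field $k_0$ for $(X,H)$, and every $k$ contains $k_0$. The \emph{$k$-closure} of an irreducible subvariety is the smallest subvariety defined over $k$ that contains it. A subvariety is \emph{$k$-dense} if its $k$-closure is the ambient variety, and a $k$-dense point is called \emph{$k$-generic}. Subschemes $Z_1,\dots,Z_N$ are \emph{independent over $k$} if they are defined over finitely generated extensions $k_1,\dots,k_N$ with $\trdeg_k(k_1\cdots k_N)=\sum\trdeg_k k_i$.

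\subsection{Outline}

Section \ref{sec:background} contains background, the Bertini arguments, and the Fujita approximation. Section \ref{sec:generic} studies blowups along generic curves. Section \ref{sec:contract} carries out the three blowups and proves the main results. Section \ref{sec:examples} gives examples.

\section{Movable classes and linear sections}\label{sec:background}

\subsection{Positivity of divisors}

We use the following standard results on a smooth projective variety of dimension $n$.
\begin{enumerate}[(P1)]
\item The movable cone is dual to the pseudoeffective cone \cite{BDPP}.
\item The volume is continuous on $N^1$, and is $C^1$ on the big cone \cite{BFJ}.
\item If $A,B$ are nef, then $\vol(A-B)\geq A^n-nA^{n-1}\cdot B$ \cite[Example 2.2.33]{Laz}.
\item If $D$ is a big integral divisor on $X$, its asymptotic multiplier ideal $\mathcal J$ has two properties: $\mathcal J(D+K_X+(n+1)H)$ is globally generated, and every section of $mD$ lies in $\mathcal J^m$ \cite[Sections 11.1--11.2]{Laz}.
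\item (Nakamaye) If $L$ is nef and big and $G$ is ample, then for $m\gg0$ the stable base locus of $mL-G$ is the union of the subvarieties $V$ with $L^{\dim V}\cdot V=0$ \cite[Theorem 10.3.5]{Laz}.
\item (Fujita) For $G$ ample and $\mathcal F$ coherent, there is $b_0$ such that $\mathcal F(L+bG)$ has no higher cohomology for all $b\geq b_0$ and all nef integral $L$ \cite[Theorem 1.4.35]{Laz}. Consequently $L+bG$ is very ample for $b$ beyond a bound independent of $L$.
\item A smooth irreducible curve of degree $d$ in projective space is cut out scheme-theoretically in degree $d$ \cite[Example 1.8.38]{Laz}.
\end{enumerate}

Let $\sigma\colon Y'\to Y$ be the blowup of a smooth projective $n$-fold along a smooth curve $R$, with exceptional divisor $F$. For an integral divisor $M$ on $Y$ we have, in integral homology,
\begin{equation}\label{eq:residual}
\sigma_*(M-F)^{n-1}=M^{n-1}-[R].
\end{equation}
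Since $K_{Y'}=K_Y+(n-2)F$, Kawamata--Viehweg vanishing gives
\begin{equation}\label{eq:KV}
M-K_Y-(n-1)F\text{ nef and big}\quad\Longrightarrow\quad H^1(Y,\cI_R(M))=0.
\end{equation}

\subsection{Basepoint free curves}

If a family as in the definition of basepoint freeness is defined over $k$, its $k$-generic member is $k$-dense and misses every $k$-subvariety of codimension at least two. The converse also holds.

\begin{lemma}\label{lem:bpf}
A smooth irreducible curve $C\subset X$ that misses every $k$-subvariety of codimension at least two is basepoint free.
\end{lemma}

\begin{proof}
The curve is $k$-dense: if it lay in a $k$-divisor, it would meet every hyperplane section of that divisor. Let $T$ be the open set of smooth connected curves in the $k$-closure of $[C]$ in the Hilbert scheme. The universal curve $\mathcal C$ over $T$ is integral and dominates $X$. So it is flat over the points of $X$ of codimension at most one, and the image of its non-flat locus lies in a $k$-closed set of codimension at least two. The curves missing that set form a neighbourhood of $[C]$ in $T$.
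\end{proof}

\begin{lemma}\label{lem:sections}
Let $W$, $R$ and $X'\subset\PP^N$ satisfy (i)--(iii) of Theorem \ref{thmB}. A general linear curve section of $X'$ maps isomorphically onto a smooth irreducible curve in $X$ with ample normal bundle. If every component of $R$ is $k_0$-dense, a very general such curve is basepoint free.
\end{lemma}

\begin{proof}
Put $U=\Bl_R(X\setminus W)$. A general section $C$ lies in $U$, and is smooth and irreducible by Bertini's theorem. The length two subschemes of fibres of $U\to X$ form a family of dimension at most $1+2(n-2)$. Each imposes $2(n-1)$ conditions on $C$. So $C$ contains none of them, and $C\to X$ is an embedding. The map $\cO_C(1)^{\oplus(n-1)}=N_{C/U}\to N_{C/X}$ is generically an isomorphism. Hence every nonzero quotient bundle of $N_{C/X}$ has positive degree, and $N_{C/X}$ is ample \cite[Theorem 6.4.15]{Laz}.

Suppose that the components of $R$ are $k_0$-dense. A $k_0$-subvariety of $X$ of codimension at least two then meets $R$ in a finite set, so its preimage in $U$ also has codimension at least two. There are countably many such subvarieties, and a very general $C$ misses them all. Now apply Lemma \ref{lem:bpf}.
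\end{proof}

\begin{lemma}\label{lem:generate}
The classes of basepoint free curves generate the group $\Halg(X)$.
\end{lemma}

\begin{proof}
Since $n\geq3$, every one-cycle is rationally equivalent to an integral combination of smooth curves \cite{Hir}. Let $Z$ be a smooth irreducible curve, and embed $\Bl_ZX$ by $mH-F$ with $m\gg0$. By Lemma \ref{lem:sections} and \eqref{eq:residual}, a very general section gives a smooth irreducible $k_0$-dense curve $Z'$ of class $m^{n-1}H^{n-1}-[Z]$. Repeating this with $Z'$ gives a basepoint free curve with class in $[Z]+\ZZ H^{n-1}$. The class $H^{n-1}$ is itself that of a basepoint free curve, by the case $R=\emptyset$ of Lemma \ref{lem:sections}.
\end{proof}

\subsection{Fujita approximations with small discrepancy}

\begin{proposition}\label{prop:fujita}
Let $\alpha$ lie in the interior of $\Mov(X)$. There is a sequence of birational morphisms $\mu\colon Y\to X$ from smooth projective varieties, with ample $\QQ$-divisors $A$ on $Y$, such that
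$$\mu_*A^{n-1}\to\alpha,\qquad A^{n-1}\cdot K_{Y/X}\to0,\qquad A^n>\tfrac34\,\alpha\cdot\mu_*A.$$
\end{proposition}

\begin{proof}
It suffices to find nef divisors $A$, since we can then add a very small ample divisor on each $Y$.

\textbf{1. Pass to a big divisor.} Maximize the volume on the compact set of pseudoeffective classes $D$ with $\alpha\cdot D=1$. By (P2), the differential of the volume at a maximum is a positive multiple of $\alpha$. After rescaling we have a big class $D$ with
$$d\vol_D=n\alpha,\qquad \vol(D)=\alpha\cdot D.$$
For any big $D$, with $\alpha$ defined by this formula, we will construct nef $A$ with the two required limits, and with $A^n\to\vol(D)$ and $\mu^*D'-A$ effective for some classes $D'\to D$. The required inequality then follows from $\alpha\cdot\mu_*A\leq\alpha\cdot D'$. By (P2) and a diagonal argument, we may assume that $D$ is rational. By scaling, we may assume that it is integral.

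Put $G=K_X+(n+1)H$ and fix $S\geq1$. For $q\geq1$ and $0\leq s\leq S$, let $\mathfrak a_s$ be the base ideal of $M_s=qD+G+sH$. Let $\mu\colon Y\to X$ resolve these ideals. Write $\mu^*M_s=B_s+Z_s$, with $B_s$ free and $\mathfrak a_s\cO_Y=\cO(-Z_s)$. By (P4) applied to $qD$, multiplication by a section of $mG$ embeds $H^0(X,mqD)$ in $H^0(Y,mB_0)$. So $A_s=B_s/q$ satisfies
\begin{equation}\label{eq:volumes}
\vol(D)\leq A_s^n\leq\vol(M_s/q).
\end{equation}
In particular $A_s^n\to\vol(D)$ as $q\to\infty$.

\textbf{2. The curve classes converge.} For $h$ ample on $X$ and $t\in\QQ$, we have
$$\vol(M_s/q+th)\geq\vol(A_s+th)\geq A_s^n+nt\,A_s^{n-1}\cdot h.$$
This follows by expansion if $t>0$, and from (P3) if $t<0$. Let $q\to\infty$, and then let $t\to0$ from either side. We get $A_s^{n-1}\cdot h\to\alpha\cdot h$. Thus $\mu_*A_s^{n-1}\to\alpha$.

\textbf{3. Differentiate the sections.} The sheaf of differential operators of order at most one on $\cO(M_s)$ is an extension of $T_X$ by $\cO_X$. By the choice of $H$, its twist by $H$ is globally generated. Hence, in local coordinates and trivializations, the first partial derivatives of any section of $M_s$ lie in $\mathfrak a_{s+1}$.

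Let $E$ be an exceptional prime divisor with $B_s^{n-1}\cdot E>0$. Let $v$, $v'$, $\kappa$ be its coefficients in $Z_s$, $Z_{s+1}$, $K_{Y/X}$. The morphism given by $|B_s|$ is generically finite on $E$. So $\mu(E)$ lies in the base locus of $|M_s|$, and $v\geq1$. Moreover there are sections $f_1,\dots,f_n$ of $M_s$ with $\ord_Ef_n=v$, such that the ratios $f_i/f_n$ for $i<n$ restrict to algebraically independent functions on $E$. The form
$$df_1\wedge\dots\wedge df_n=f_n^{n-1}\,d(f_1/f_n)\wedge\dots\wedge d(f_{n-1}/f_n)\wedge df_n$$
has order $nv-1$ along $E$. So the Jacobian of the $f_i$ in coordinates on $X$ has order $nv-1-\kappa$. This Jacobian lies in $\mathfrak a_{s+1}^n$, and therefore $v-v'\geq\kappa/n$. As $Z_s-Z_{s+1}$ is effective, we conclude that
$$B_s^{n-1}\cdot(Z_s-Z_{s+1})\geq\tfrac1nB_s^{n-1}\cdot K_{Y/X}.$$

\textbf{4. Sum over $s$.} The nef divisors $B_{s+1}$ and $B_s+H$ differ by $Z_s-Z_{s+1}$. Factoring the difference of their $n$-th powers gives
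$$B_{s+1}^n\geq(B_s+H)^n+B_s^{n-1}\cdot(Z_s-Z_{s+1})\geq B_s^n+nB_s^{n-1}\cdot H+\tfrac1nB_s^{n-1}\cdot K_{Y/X}.$$
Summing and using \eqref{eq:volumes}, we find
$$q\Big(\vol\big(D+\tfrac1q(G+SH)\big)-\vol(D)\Big)\geq\sum_{s<S}\Big(nA_s^{n-1}\cdot H+\tfrac1nA_s^{n-1}\cdot K_{Y/X}\Big).$$
The left side tends to $n\alpha\cdot(G+SH)$. By Step 2 the terms in $H$ cancel in the limit, so
$$\limsup_{q\to\infty}\ \min_{s<S}A_s^{n-1}\cdot K_{Y/X}\leq n^2\,\alpha\cdot G/S.$$
Since $S$ is arbitrary, this gives the required sequence.
\end{proof}

\section{Generic curves}\label{sec:generic}

\subsection{Independent centres}

A point of an $n$-fold is algebraically independent from all but $n$ members of an independent collection. This turns the existence of one section into a bound for all curves.

\begin{lemma}\label{lem:exchange}
Let $Y$ be a projective variety of dimension at most $n$, with an ample divisor $G$ and a $\QQ$-Cartier divisor $P$, all defined over $k$. Let $Z_1,\dots,Z_N$ be disjoint closed subschemes, independent over $k$, with each $\cI_{Z_i}(G)$ globally generated. Let $F=\sum F_i$ be the exceptional divisor of their blowup. Let $\Gamma$ be an irreducible curve in the blowup, and let $V$ be the $k$-closure of its image in $Y$. If $\cO_V(mP)$ has a nonzero section lying in $\prod\cI_{Z_i}^m\cO_V$ for some $m>0$, then
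$$F\cdot\Gamma\leq(P+nG)\cdot\Gamma.$$
\end{lemma}

\begin{proof}
Since $k$ is countable, the image of $\Gamma$ contains a $k$-generic point $p$ of $V$. Let $k_i$ be fields of definition of the $Z_i$ that witness their independence. Let $t_i$ be the transcendence degree of $p$ over $k_1\cdots k_i$, with $t_0=\dim V$. Put $I=\{i:t_i=t_{i-1}\}$. At most $n$ indices lie outside $I$.

For $i\in I$, the field $k_i$ has the same transcendence degree over $k(p)k_1\cdots k_{i-1}$ as over $k$. So the compositum $k_I$ of these fields has the same transcendence degree over $k(p)$ as over $k$. Equivalently, $p$ is still a generic point of $V$ over $k_I$.

There is a nonzero section of $\cO_V(mP)$ in $\prod_{i\in I}\cI_{Z_i}^m\cO_V$, and by flat base change there is one defined over $k_I$. It does not vanish at $p$. Its pullback to the normalization of $\Gamma$ is therefore nonzero, and vanishes on $m\sum_{i\in I}F_i$. Thus $\sum_{i\in I}F_i\cdot\Gamma\leq P\cdot\Gamma$. For each remaining index we use $F_i\cdot\Gamma\leq G\cdot\Gamma$.
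\end{proof}

\begin{lemma}\label{lem:points}
In the setting of Lemma \ref{lem:exchange}, suppose that the $Z_i$ are $k$-generic points, and that $P$ is nef with $P^{\dim Y}>N$. Then $P+nG-F$ is nef.
\end{lemma}

\begin{proof}
If $\Gamma$ misses $F$ there is nothing to prove. Otherwise $V=Y$, and the section exists by asymptotic Riemann--Roch, because the $Z_i$ are smooth points.
\end{proof}

\begin{lemma}\label{lem:curves}
In the setting of Lemma \ref{lem:exchange}, suppose that $Y$ is smooth of dimension $n$ and that the $Z_i$ are smooth irreducible $k$-dense curves, with union $R$. Suppose that $P$ is nef and $P^n>nP\cdot R$. If $V=Y$, or if $V$ is a divisor with $P^{n-1}\cdot V>R\cdot V$, then $F\cdot\Gamma\leq(P+nG)\cdot\Gamma$.
\end{lemma}

\begin{proof}
We produce the section required by Lemma \ref{lem:exchange}. Suppose first that $V=Y$. The curve $Z_i$ is the $k$-generic member of its $k$-closure in the Hilbert scheme, and that family dominates $Y$. By generic smoothness, the normal bundle of $Z_i$ is generically generated by global sections. So the conormal bundle embeds in $\cO_{Z_i}^{\oplus(n-1)}$. Filtering by powers of $\cI_R$ gives
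$$h^0\big(\cO_Y(mP)\otimes\cO_Y/\cI_R^m\big)\leq\binom{m+n-2}{n-1}(mP\cdot R+N).$$
For large divisible $m$, this is less than $h^0(Y,mP)\sim m^nP^n/n!$.

If $V$ is a divisor, then $R\cap V$ is finite of length $R\cdot V$. The same filtration shows that $\cO_V/\cI_R^m\cO_V$ has length at most $\binom{m+n-2}{n-1}R\cdot V$. For large divisible $m$, this is less than $h^0(V,mP)\sim m^{n-1}P^{n-1}\cdot V/(n-1)!$.
\end{proof}

\subsection{Curves with prescribed jets}

We now construct generic curves that meet the exceptional divisor only once, and follow a given curve there.

\begin{proposition}\label{prop:jets}
Let $\mu\colon Y\to X$ be birational with $Y$ smooth and projective. Let $G$ be ample on $Y$, and let $j\geq1$. There is a constant $c$, depending only on these data, with the following property.

Let $C\subset Y$ be a smooth curve meeting $\Exc(\mu)$ transversally at distinct smooth points $y_1,\dots,y_N$, and possibly elsewhere. Let $\kappa_i\geq1$ be the coefficient in $K_{Y/X}$ of the component through $y_i$. Then there are disjoint smooth irreducible curves $R_1,\dots,R_N\subset Y$, each moving in a covering family and having $k_0$-dense image in $X$, such that:
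\begin{enumerate}[(a)]
\item $R_i$ meets $\Exc(\mu)$ only at $y_i$, and transversally;
\item every local function at $y_i$ that vanishes on $C$ vanishes to order at least $j$ on $R_i$;
\item $\mu_*R_i=n2^{n-1}(2\kappa_i+j+1)H^{n-1}$;
\item put $R=\bigcup R_i$, and let $P$ be a nef $\QQ$-divisor with $P^n>nP\cdot R$ and with $P^{n-1}\cdot V>R\cdot V$ for every non-exceptional prime divisor $V$; then
$$F\cdot\Gamma\leq(P+cG)\cdot\Gamma$$
for every irreducible curve $\Gamma\subset\Bl_RY$ whose image is not contained in $\Exc(\mu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
At each $y_i$ choose regular parameters $z,u_1,\dots,u_{n-1}$ with $\Exc(\mu)=\{z=0\}$ and $C=\{u=0\}$. Choose $k$ over which all these data, and generators of the N\'eron--Severi group of $Y$, are defined.

\textbf{1. Construct the curves.} We work at one point $y=y_i$ and drop the index. Put $\ell=2\kappa+j$. For $w\in\CC^{n-1}$, let $a(t)$ be the formal arc $z=t$, $u=wt^j$. Let $\xi\subset X\times\PP^1$ be the graph of $\mu\circ a$ modulo $t^\ell$. It is supported at $o=(\mu(y),0)$.

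The ideal of $\xi$ is generated by sections of $\cO(H)\boxtimes\cO(\ell)$. Indeed, choose homogeneous coordinates with $x_0(o)\neq0$, and let $g_s(t)$ be the truncation of $x_s/x_0$ along the arc. Then the sections $t^\ell x_s$ and $x_s-g_s(t)x_0$ generate. It follows that the sections of $\cO(2H)\boxtimes\cO(\ell+1)$ vanishing on $\xi$ generate its ideal, and embed $(X\times\PP^1)\setminus\{o\}$.

Let $\tilde R$ be the intersection of $n$ such sections. We choose the coordinates of $w$, and the coefficients of these sections in a basis defined over $k(w)$, to be algebraically independent over $k$. We do this jointly for all the points $y_i$.

Near $o$, the curve $\tilde R$ is the graph of an arc $\mu(a(t))+t^\ell b(t)$, in formal coordinates on $X$. Away from $o$, it is a generic linear section. So $\tilde R$ is smooth and irreducible, and its image in $X$ is $k$-dense. The image of $\tilde R\setminus\{o\}$ misses every $k$-subvariety of codimension at least two, and misses the curves constructed for the other points. The length two subschemes of fibres of $X\times\PP^1\to X$ form a family of dimension $n+2<2n$. Hence $\tilde R\setminus\{o\}\to X$ is an injective immersion, and it avoids $\mu(\Exc(\mu))$. Let $R_i$ be the image of the lift $\tilde R\to Y$. The class of $\tilde R$ gives (c). Being $k$-dense, $R_i$ moves in a covering family.

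\textbf{2. Compute the jet of the lift.} Let $J(t)$ be the Jacobian matrix of $\mu$ along $a$. Its determinant has order $\kappa$, so $t^\kappa J^{-1}$ has entries in $\CC[[t]]$. For $v\in\CC[[t]]^n$, Taylor expansion gives
$$\mu(a+t^{\ell-\kappa}v)=\mu(a)+t^{\ell-\kappa}Jv+t^{2\ell-2\kappa}Q(v),$$
where $Q$ is a $t$-adically convergent series with coefficients in $\CC[[t]]$. This equals $\mu(a)+t^\ell b$ exactly when
$$v=t^\kappa J^{-1}\big(b-t^jQ(v)\big).$$
The right side is a contraction, so there is a solution. The lift of the arc to $Y$ is unique, and $\ell-\kappa\geq j+1$. So the lift agrees with $a$ modulo $t^{j+1}$. Thus $R_i$ is smooth at $y$, with equations
\begin{equation}\label{eq:jet}
u=wz^j+O(z^{j+1}).
\end{equation}
This proves (a) and (b).

\textbf{3. Prove the inequality.} By (a) and (c), the numerical class of $R_i$ lies in a finite set depending only on $\mu$ and $j$. By (P7), $\cI_{R_i}(c_1G)$ is globally generated for a uniform $c_1$. The $R_i$ are independent over $k$. Since (d) is numerical, we may assume that $P$ is defined over $k$.

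Let $V$ be the $k$-closure of the image of $\Gamma$. If $V$ has codimension at most one, Lemma \ref{lem:curves} gives (d) as soon as $c\geq nc_1$.

Otherwise $V$ meets $R_i$ at most in $y_i$. We claim that on each branch of the image of $\Gamma$ at $y_i$ we have $\ord\cI_{R_i}\leq j\ord z$. If not, \eqref{eq:jet} shows that $u/z^j$ tends to $w$ along the branch. Then $w$ lies in the closure of the image of the rational map $u/z^j\colon V\dashrightarrow\mathbb A^{n-1}$. This closure is defined over $k$ and has dimension at most $n-2$, which contradicts the choice of $w$. Summing over the branches gives $F\cdot\Gamma\leq j\Exc(\mu)\cdot\Gamma$. So it suffices to take $c$ large enough that $cG-j\Exc(\mu)$ is also nef.
\end{proof}

\section{Contractions and exact classes}\label{sec:contract}

We fix some terminology in Section \ref{sec:models}. The three blowups described in the introduction are then carried out in Sections \ref{sec:nef}, \ref{sec:semiample} and \ref{sec:exact}.

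\subsection{Models}\label{sec:models}

\begin{definition}
Let $W\subset X$ be closed of codimension at least two. A \emph{$W$-model} is a birational morphism $\mu\colon Y\to X$, with $Y$ smooth and projective, such that $E=\mu^{-1}(W)$ is a divisor and $Y\setminus E\to X\setminus W$ is the blowup of a smooth closed curve with $k_0$-dense components. The curve and $E$ may be empty, and $E$ carries its reduced structure.

For $\QQ$-divisors on $Y$, write $L\succeq L'$ if $L\cdot\Gamma\geq L'\cdot\Gamma$ for every irreducible curve $\Gamma\not\subset E$. Call $L$ \emph{adapted} if $L$ is nef, $L^{n-1}\cdot E=0$, and $L\succeq G$ for some ample $\QQ$-divisor $G$.
\end{definition}

The relation $\succeq$ is preserved by pullback between $W$-models. If $L\succeq L'$ and both are nef, then every subvariety $V\not\subset E$ of dimension $r$ satisfies
\begin{equation}\label{eq:compare}
L^r\cdot V\geq L'^{\,r}\cdot V.
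\end{equation}
Indeed, the difference is $(L-L')\cdot\sum_iL^iL'^{\,r-1-i}\cdot V$. Each term of the sum is a limit of classes of effective one-cycles with no component in $E$.

\begin{lemma}\label{lem:adapted}
Let $L$ be adapted.
\begin{enumerate}[(i)]
\item The stable base locus of $L$ lies in $E$.
\item After blowing up smooth centres over $E$, the divisor $L$ remains adapted and has a multiple linearly equivalent to $G+\Delta$, with $G$ very ample and $\Delta$ effective with support $E$.
\item If $L$ is semiample, its contraction $\psi\colon Y\to X'$ identifies $Y\setminus E$ with an open subset whose complement has codimension at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:compare}, $L$ is big on every subvariety not contained in $E$. By (P5), there is an ample $G_1$ and a multiple $mL$ such that $|mL-G_1|$ has base locus in $E$. This gives (i).

Resolve the base ideal. Then $mL$ is the sum of $G_1$, a free divisor, and an effective divisor supported over $W$. Subtracting a suitable small effective exceptional $\QQ$-divisor from $G_1$ makes it ample. Clearing denominators gives $G+\Delta$ with $\Delta$ supported in the new $E$, and $G+\Delta\succeq G$. The projection formula shows that $L^{n-1}\cdot E=0$ still holds. So $L$ is not big on any component of $E$, and each component must occur in $\Delta$. This gives (ii).

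The morphism $\psi$ is birational onto a normal variety, has connected fibres, and contracts only curves in $E$. It lowers the dimension of each component of $E$. This gives (iii).
\end{proof}

We will twice use the following observation. Let $M$ be very ample on a $W$-model $Y$. Suppose that sections $s_1,\dots,s_{n-1}$ of $M$ cut out a curve meeting $\Exc(\mu)$ transversally. Apply Proposition \ref{prop:jets} at all the points where this curve meets $E$. Then $Y'=\Bl_RY$ is a $W$-model, and the preimage $E'$ of $E$ is the blowup of $E$ at these points. The $s_l|_E$ generate the ideal of the points. Hence
\begin{equation}\label{eq:generated}
(M-F)|_{E'}\text{ is generated by the }n-1\text{ sections induced by the }s_l|_E.
\end{equation}
In particular $M-F$ is nef on $E'$, and $(M-F)^{n-1}\cdot E'=0$.

If in addition $M-F\succeq B$ for an ample $\QQ$-divisor $B$ on $Y$, then $M-F$ is adapted. Indeed, it is nef, and it dominates $(1-\eta)B+\eta(M-F)$, which is ample on $Y'$ for small $\eta>0$.

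\subsection{An adapted divisor}\label{sec:nef}

\begin{proposition}\label{prop:nef}
Let $\alpha$ lie in the interior of $\Mov(X)$. There are a set $W$, a $W$-model $\mu\colon Y\to X$ and an adapted $L$, with $\mu_*L^{n-1}$ arbitrarily close to $\alpha$, such that
\begin{equation}\label{eq:uniform}
L^n>\lambda\,\alpha\cdot\mu_*L,\qquad L^{n-1}\cdot V>\lambda\,\alpha\cdot\mu_*V
\end{equation}
for every non-exceptional prime divisor $V$, where $\lambda=2/3$.
\end{proposition}

\begin{proof}
Fix a small rational $\epsilon>0$ with $\frac34(1-2\epsilon)^n>\frac23$. Take $\mu\colon Y\to X$ and $A$ from Proposition \ref{prop:fujita}. Put $E=\Exc(\mu)$ and $W=\mu(E)$. Set
$$\tau=n2^n\,A^{n-1}\cdot(K_{Y/X}+E),\qquad \alpha'=\mu_*A^{n-1}-\tau H^{n-1}.$$
Since $E\leq K_{Y/X}$, we have $\tau\to0$ along the sequence. So we may assume that $\alpha'$ is as close to $\alpha$ as desired, and that
$$\alpha'\geq\tfrac34\alpha,\qquad \tau H^{n-1}\leq\frac{\epsilon^{n-1}}{2n}\,\alpha.$$

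Let $d$ be large and divisible, and let $C$ be a general complete intersection curve of members of $|dA|$. Apply Proposition \ref{prop:jets} with $j=1$ to all points of $C\cap E$. The resulting curve $R$ satisfies $\mu_*R=d^{n-1}\tau H^{n-1}$, and $d^{n-1}A^{n-1}-[R]$ is orthogonal to every component of $E$. As $R$ is movable, every non-exceptional prime divisor $V$ satisfies
\begin{equation}\label{eq:AV}
A^{n-1}\cdot V\geq(A^{n-1}-d^{1-n}[R])\cdot V=\alpha'\cdot\mu_*V\geq\tfrac34\,\alpha\cdot\mu_*V.
\end{equation}

We check the hypotheses of Proposition \ref{prop:jets}(d) for $P=\epsilon dA$. The divisors $\mu^*\mu_*A-A$ and $\mu^*\mu_*V-V$ are effective, the first by the negativity lemma. Therefore
\begin{align*}
nP\cdot R&\leq n\epsilon d^n\tau\,H^{n-1}\cdot\mu_*A\leq\tfrac12(\epsilon d)^n\,\alpha\cdot\mu_*A<P^n,\\
R\cdot V&\leq d^{n-1}\tau\,H^{n-1}\cdot\mu_*V\leq\tfrac1{2n}(\epsilon d)^{n-1}\,\alpha\cdot\mu_*V<P^{n-1}\cdot V.
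\end{align*}
The constant $c$ does not depend on $d$. So for large $d$, the divisor $L=A-F/d$ on $\Bl_RY$ satisfies $L\succeq(1-2\epsilon)A$. By the observation in Section \ref{sec:models}, it is adapted.

By \eqref{eq:residual}, $L^{n-1}$ pushes forward to $\alpha'$. The divisors $L$ and $A$ have the same pushforward to $X$. Now \eqref{eq:uniform} follows from \eqref{eq:compare}, \eqref{eq:AV} and the inequality in Proposition \ref{prop:fujita}.
\end{proof}

\subsection{A semiample divisor}\label{sec:semiample}

The sections in \eqref{eq:generated} need not extend off $E'$. We now arrange that they do. The equality $L^{n-1}\cdot E=0$ is used twice: it makes the number of new curves small, and it bounds the order of the jets they must follow.

\begin{proposition}\label{prop:semiample}
In Proposition \ref{prop:nef}, one can take $L$ to be semiample, with $\lambda=1/2$.
\end{proposition}

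\begin{proof}
Start with $(Y,L)$ from Proposition \ref{prop:nef}. The statement is invariant under $(L,\alpha)\mapsto(tL,t^{n-1}\alpha)$. So by Lemma \ref{lem:adapted}(ii) we may assume that $L=G+\Delta$, and in particular $L\succeq G$. Fix a rational $0<\epsilon<1/(4n)$ with $\frac23(1-2\epsilon)^n>\frac12$.

\textbf{1. Count points and sections.} For a component $E_i$ of $E$, let $\nu_i\leq n-2$ be the largest integer with $L^{\nu_i}G^{n-1-\nu_i}\cdot E_i>0$. Choose a subvariety $T_i\subset E_i$ of dimension $\nu_i$ with $L^{\nu_i}\cdot T_i>0$. By (P6), we can fix $b>0$ such that $bG-K_Y$ is ample and, for every $q\geq0$, the divisor
$$M=qL+bG$$
is very ample and the sheaves $\cI_{T_i}(M)$ and $\cO_{T_i}(M)$ have no higher cohomology. We will take $q$ large.

Put $N_i=M^{n-1}\cdot E_i$, and let $h_i\geq n$ be the rank of $H^0(Y,M)\to H^0(E_i,M)$. Then $N_i=O(q^{\nu_i})$, while $h_i\geq h^0(T_i,M)\sim q^{\nu_i}L^{\nu_i}\cdot T_i/\nu_i!$. Hence there is an integer $r\geq1$, independent of $q$, with
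$$N_i\leq r(h_i-n+1)\qquad\text{for all }i.$$

\textbf{2. Split the points into independent groups.} Let all the data so far be defined over $k$. Let $(s_1,\dots,s_{n-1})$ be a $k$-generic tuple of sections of $M$, cutting out a curve $C$. Then $C\cap E_i$ is the section of the nondegenerate variety $E_i\subset\PP^{h_i-1}$ by a generic linear space $\Lambda$ of codimension $n-1$.

By the general position theorem \cite[Chapter III, Section 1]{ACGH}, applied to a general curve section of $E_i$, any $t\leq h_i-n+1$ of these points are linearly independent. The linear spaces containing them form a subvariety of codimension $t(n-1)$ in the Grassmannian. As $\Lambda$ is $k$-generic, the coordinates of the $t$ points have transcendence degree at least $t(n-1)$ over $k$. So they are independent $k$-generic points of $E_i$. Thus $C\cap E_i$ splits into at most $r$ groups of independent generic points.

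Put $\theta=1/(2r(n-1))$ and $P_0=\theta(qL+\theta^{-n}bG)$. Because $L^{n-1}\cdot E_i=0$, every nonzero term in the expansion of $M^{n-1}\cdot E_i$ contains a factor $G$. Comparing term by term gives
$$P_0^{n-1}\cdot E_i\geq\theta^{-1}N_i>N_i.$$
Apply Lemma \ref{lem:points} on $E_i$ to each group, and add the results. We obtain an integer $j\geq1$, \emph{independent of $q$}, such that
\begin{equation}\label{eq:onE}
\tfrac q2L+jG-(n-1)F\ \text{ is nef on the blowup of $E$ at $C\cap E$},
\end{equation}
where $F$ is the exceptional divisor. For instance, $j=r(n-1)(\theta^{1-n}b+n)$ works.

\textbf{3. Blow up curves that follow $C$.} Let $j'$ be the largest coefficient of $j\Delta$, or $1$ if $E$ is empty. Apply Proposition \ref{prop:jets} with order $j'$ to all points of $C\cap E$. Let $R$ be the resulting curve and $Y'=\Bl_RY$.

There are $O(q^{n-2})$ components of $R$, and their classes lie in a finite set independent of $q$. So $G\cdot R=O(q^{n-2})$. Also $R\cdot V\leq O(q^{n-2})\,G^{n-1}\cdot V$ uniformly in the effective divisor $V$, because $G^{n-1}$ is positive on all nonzero pseudoeffective classes. Hence $P=\epsilon qG$ satisfies the hypotheses of Proposition \ref{prop:jets}(d) for large $q$.

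The components of $\Exc(\mu)$ outside $E$ do not meet $R$, so $F$ has degree zero on curves lying over them. We conclude that
\begin{equation}\label{eq:offE}
2\epsilon qL\succeq(\epsilon q+c)G\succeq F.
\end{equation}
Thus $M-F\succeq(1-2\epsilon)qL+bG$. By the observation in Section \ref{sec:models}, $M-F$ is adapted.

\textbf{4. Extend the sections.} Write
$$M-j\Delta-K_Y-(n-1)F=\big((q-j)L+jG-(n-1)F\big)+(bG-K_Y).$$
Suppose that $q\geq2j$. The first summand is nonnegative on curves in $E'$ by \eqref{eq:onE}, and on all other curves by \eqref{eq:offE}. So the sum is nef and big, and \eqref{eq:KV} shows that
$$H^0(Y,M-j\Delta)\to H^0(R,M-j\Delta)$$
is surjective.

By Proposition \ref{prop:jets}(b), each $s_l|_R$ vanishes on $j\Delta|_R$. So we can subtract from $s_l$ a section vanishing on $j\Delta$, to obtain a section $s_l'$ that vanishes on $R$. Since $\Delta$ has support $E$, we have $s_l'|_E=s_l|_E$. By \eqref{eq:generated}, the $s_l'$ are global sections of $M-F$ with no common zero on $E'$. By Lemma \ref{lem:adapted}(i), the stable base locus of $M-F$ lies in $E'$. It is therefore empty.

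Put $L'=(M-F)/q$. This divisor is adapted and semiample, and $L'\succeq(1-2\epsilon)L$. As $q\to\infty$, the pushforwards of $L'$ and $L'^{\,n-1}$ to $X$ tend to those of $L$ and $L^{n-1}$; for the latter we use \eqref{eq:residual} and $[R]=O(q^{n-2})$. Finally, \eqref{eq:compare} and the choice of $\epsilon$ give \eqref{eq:uniform} for $L'$ with $\lambda=1/2$, once $q$ is large.
\end{proof}

\subsection{Correcting the class}\label{sec:exact}

The constant $\lambda$ does not deteriorate as the approximation improves. This lets us remove the remaining error.

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
We prove Theorem \ref{thmB} with the additional property that the components of $R$ are $k_0$-dense. Theorem \ref{thmA} then follows from Lemma \ref{lem:sections}.

Suppose that this statement fails for infinitely many classes. Then it fails for a sequence $\beta_\nu$ with $\beta_\nu/t_\nu\to\alpha$ in $N_1(X)$, where $t_\nu\to\infty$ and $\alpha\in K\setminus\{0\}$. We show that it holds for $\beta_\nu$ when $\nu$ is large.

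\textbf{1. Choose a model with slightly too large a class.} By Lemma \ref{lem:generate}, there are families of basepoint free curves whose classes $\gamma_1,\dots,\gamma_r$ generate $\Halg(X)$. They span a full-dimensional cone $\Sigma\subset\Mov(X)$.

There is a class $\gamma_*$ such that every element of $\Halg(X)$ with image in $\gamma_*+\Sigma$ is a nonnegative integral combination of the $\gamma_l$. To see this, note that only finitely many elements have image in $\sum[0,1]\gamma_l$, and take $\gamma_*$ to be a large multiple of $\sum\gamma_l$.

Put $\theta=1/(4n)$. Choose $\gamma_0$ in the interior of $\Sigma$ so small that $\frac{\theta^{n-1}}{2n}\alpha-\gamma_0$ lies in the interior of $\Mov(X)$. Apply Proposition \ref{prop:semiample} to $\alpha+\gamma_0$. We obtain a $W$-model $Y$ and a semiample adapted $L$ such that
$$\gamma_\infty=\mu_*L^{n-1}-\alpha$$
satisfies the same two open conditions as $\gamma_0$. Since $\gamma_0$ is movable, \eqref{eq:uniform} holds for $\alpha$ with $\lambda=1/2$.

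By Lemma \ref{lem:adapted}, and after rescaling $L$, $\alpha$ and the $t_\nu$, we may assume that $L=G+\Delta$ and that $L$ is the pullback of a very ample $\cO(1)$ under its contraction $\psi\colon Y\to X'$. Fix $j\geq1$ with $jG-K_Y$ ample. Choose $k$ over which all these data, including the $r$ families, are defined.

\textbf{2. Represent the error by generic curves.} Put $m=\lfloor t_\nu^{1/(n-1)}\rfloor$ and
$$\gamma=m^{n-1}\mu_*L^{n-1}-\beta_\nu\in\Halg(X).$$
Then $\gamma/m^{n-1}\to\gamma_\infty$. So for large $\nu$, the class $\gamma$ is a nonnegative integral combination of the $\gamma_l$, and
$$\gamma\leq\frac{(\theta m)^{n-1}}{2n}\,\alpha.$$
Let $R'$ be a union of independent $k$-generic members of the $r$ families, with total class $\gamma$. Its components are disjoint and $k$-dense, and they miss every $k$-subvariety of codimension at least two. In particular they miss $\mu(\Exc(\mu))$, and we may regard $R'$ as a curve in $Y$ or in $X'$.

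Put $P=\theta mL$. By \eqref{eq:uniform}, for every non-exceptional prime divisor $V$ we have
$$nP\cdot R'=n\theta m\,\gamma\cdot\mu_*L<P^n,\qquad R'\cdot V=\gamma\cdot\mu_*V<P^{n-1}\cdot V.$$
Let $\Gamma$ be an irreducible curve in $\Bl_{R'}Y$. If the $k$-closure of its image lies in $\Exc(\mu)$ or has codimension at least two, then $F\cdot\Gamma=0$. Otherwise Lemma \ref{lem:curves} applies. Using (P7) and $L\succeq G$, we conclude that $(\theta m+c)L-F$ is nef, for a constant $c$ independent of $\nu$.

\textbf{3. Embed the blowup.} For large $\nu$ and every integer $m'\geq m/2$, the divisor
$$m'L-j\Delta-K_Y-(n-1)F=\big((m'-j)L-(n-1)F\big)+(jG-K_Y)$$
is nef and big. Since $R'$ misses $\Delta$, \eqref{eq:KV} shows that $H^0(X',\cO(m'))=H^0(Y,m'L)$ surjects onto $H^0(R',\cO(m'))$. For large $\nu$, the sheaves $\cO_{X'}(m')$ and $\cO_{R'}(m')$ have no higher cohomology; for the second, note that the components of $R'$ have bounded genus. Therefore $H^i(X',\cI_{R'}(m'))=0$ for all $i>0$ and all $m'\geq m/2$.

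By Castelnuovo--Mumford regularity, $\cI_{R'}(m-1)$ is globally generated. Hence $\cO(m)(-F)$ is very ample on $X''=\Bl_{R'}X'$.

Let $R\subset X\setminus W$ be the disjoint union of $R'$ and the curve blown up by the $W$-model $Y$. By Lemma \ref{lem:adapted}(iii), $X''$ contains $\Bl_R(X\setminus W)$ with complement of codimension at least two. By Lemma \ref{lem:sections}, a general linear curve section of $X''$ embeds in $X$. It is a complete intersection of members of $|mL-F|$ on $\Bl_{R'}Y$. So by \eqref{eq:residual}, its class in $H_2(X,\ZZ)$ is
$$m^{n-1}\mu_*L^{n-1}-\gamma=\beta_\nu.$$
This contradicts the choice of $\beta_\nu$.
\end{proof}

Corollary \ref{corC} follows by taking $K$ to be a rational ray, since basepoint free curves are movable.

\section{Examples}\label{sec:examples}

\subsection{Classes near the boundary}

\begin{example}
Let $X=B\times\PP^1\times\PP^1$, where $B$ is a curve of positive genus. A curve class is a triple $(a,b,c)$ of degrees over the three factors, and $\Mov(X)$ is the positive octant.

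For $c\geq1$, the class $(1,1,c)$ lies in the interior. An irreducible curve in this class would be birational to both $B$ and $\PP^1$, so there is none. Thus Theorem \ref{thmA} can have exceptions, and the whole interior can contain infinitely many of them.

On the boundary, an irreducible curve of class $(0,b,0)$ is a fibre of a projection, which forces $b=1$. So the theorem fails for boundary rays.
\end{example}

\subsection{The role of the curve $R$}

\begin{example}
Let $X=\PP^3$, and suppose that $R=\emptyset$ in Theorem \ref{thmB}. The hyperplane bundle of $X'$ restricts to some $\cO(m)$ on $\PP^3\setminus W$. A general linear curve section $C$ is a complete curve in $\PP^3\setminus W$, and is cut out there by two surfaces of degree $m$ with no common component. The intersection of these surfaces is connected, so it equals $C$. Hence $\deg C=m^2$. The blowup in Theorem \ref{thmB} is therefore needed for every degree that is not a square.
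\end{example}

\end{document}
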